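# AN ALGORITHM TO CLASSIFY THE HEEGAARD SPLITTINGS OF 3-MANIFOLDS WITH HYPERBOLIC PIECES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

To classify the Heegaard splittings of a 3-manifold in a given genus, one must list them and then recognise the repetitions in the list. Lackenby [10] gave an algorithm for the first task when the manifold is simple and has non-empty boundary. Here we carry out both tasks for a class of manifolds that may contain essential tori.

Let $M$ be a compact connected orientable irreducible 3-manifold, other than a ball, whose boundary is empty or incompressible. We say that $M$ has *hyperbolic type* if no piece of its torus decomposition is Seifert fibred. Such a manifold contains finitely many incompressible tori $T$ up to isotopy. Each class in $H_1(T;\mathbb Z)$ determines a Dehn twist along $T$. Hence the free abelian group
$$\mathcal D(M)=\bigoplus_T H_1(T;\mathbb Z)$$
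acts on isotopy classes of surfaces in $M$. We call its elements *twists*.

**Theorem 1.1.** *Let $M$ have hyperbolic type. There are algorithms to determine the Heegaard genus of $M$ and to decide whether two Heegaard surfaces for $M$ are ambient isotopic. Moreover, given $n$, there is an algorithm that finds Heegaard surfaces $H_1,\dots,H_r$ and subgroups $S_1,\dots,S_r$ of $\mathcal D(M)$ with the following property. Every Heegaard surface of genus at most $n$ is ambient isotopic to $\tau H_i$ for exactly one $i$ and exactly one coset $\tau S_i$.*

The input is a triangulation of $M$, and the surfaces may be stabilised or weakly reducible. If $M$ is simple, all twists act trivially, and we recover Theorem 1.1 of [10] with a list free of repetitions. In a toroidal manifold, twisting can produce infinitely many isotopy classes in one genus (see [11]). The subgroups $S_i$ say exactly when this happens.

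**Corollary 1.2.** *Let $L$ be a link in $S^3$ whose exterior has hyperbolic type, for example a Whitehead double of a hyperbolic knot. There is an algorithm to decide whether two tunnel systems for $L$ are slide-equivalent.*

**Corollary 1.3.** *Let $M$ be closed and of hyperbolic type. There is an algorithm to decide whether two Heegaard surfaces for $M$ differ by a homeomorphism of $M$.*

Lists that may contain repetitions were obtained by Johannson [7] for Haken manifolds and by Li [11] for closed atoroidal manifolds. Two earlier results remove repetitions. Johnson [8] did this for the manifolds considered in [10]. Colding, Gabai and Ketover [4] did it for the irreducible splittings of closed non-Haken hyperbolic manifolds. Both arguments bound the weight or area of all the surfaces in an isotopy. An essential torus destroys these bounds, because a surface of bounded genus can spiral around it arbitrarily often.

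We begin, as in [4], with a two-parameter min-max argument. However, we let the tori shrink as the metric varies, and we differentiate the width. This bounds area in the hyperbolic pieces but gives no control near the tori. There we argue topologically.

The method does not cover Seifert pieces, so it falls short of a classification for all 3-manifolds. We also make no estimate of running time.

The ingredients have the following origins. Section 2 is standard. The area bound in Section 3 is new. It combines the min-max theorem of [4] with Struwe's device of differentiating a min-max value [18], in the form used by Marques, Neves and Song [12]. Section 4 applies it to incompressible surfaces. Section 5 deals with weak reductions by induction on genus, using results of Casson and Gordon [3], Scharlemann [16], and Freedman and Scharlemann [5]. Section 6 treats the regions near the tori. The square of surfaces used there is adapted from [1] and [4], and the detours in Proposition 6.4 are new. Section 7 gives the algorithms.

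## 2. Twists and relations

Surfaces are orientable, except for the minimal surfaces in Section 3. Incompressible surfaces have no sphere components. The genus of a disconnected surface is the sum of the genera of its components. Heegaard surfaces are transversely oriented, so they have a negative and a positive side. The unoriented statements follow by trying both orientations.

An object is *explicit* if it is given by finite data. We use the standard algorithms for finding compression discs and torus decompositions [13]. An isotopy between explicit objects that is known to exist can be found by exhaustive search. A quantity is *bounded* if it has an upper bound computable from the manifold and the genus.

A *product* is a manifold $S\times I$, where $S$ is a closed connected surface. A Heegaard splitting of a product is determined by its genus and its partition of the boundary [17]. So products need no further attention.

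**Lemma 2.1.** *Let $N$ have hyperbolic type and not be a product.*

1. *One can construct a closed manifold $Q\supset N$ of hyperbolic type in which $\partial N$ is incompressible, with $\mathcal D(Q)=\mathcal D(N)$.*
2. *Let $F\subset N$ be a closed incompressible surface. Each component $N'$ of $N$ cut along $F$ is a product or has hyperbolic type.*
3. *Let $h$ be a homeomorphism of $N$ that is isotopic to the identity and preserves $F$. If $N'$ is not a product, then $h$ preserves $N'$, and $h|N'$ is isotopic to the identity.*

*Proof.* (1) Attach to each boundary component a simple manifold with connected boundary of the same genus [15]. These caps contain no essential annuli or tori. So every incompressible torus in $Q$ is isotopic into $N$, and no Seifert piece is created.

(2) The manifold $N'$ is irreducible and has incompressible boundary. A Seifert piece of $N'$ is isotopic into the characteristic Seifert submanifold of $N$, which consists of copies of $T^2\times I$. So it can occur only when $N'=T^2\times I$.

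(3) No boundary component of $N'$ carries $\pi_1N'$. Hence $\pi_1N'$ fixes exactly one vertex of the tree dual to $F$, and is its own normaliser. It follows that $h$ preserves $N'$ and induces an inner automorphism of $\pi_1N'$. Since $h$ preserves orientation, Waldhausen's theorem [19] applies. $\square$

Fix $N$ and $Q$ as above, and write $\mathcal D=\mathcal D(Q)$. A surface in $Q$ is *admissible* if it is isotopic to a Heegaard surface for $N$.

If $H$ is a Heegaard surface for $N$, then $N$ is the union of the characteristic compression bodies on the two sides of $H$ in $Q$. These are unique up to isotopy [2]. Applying (3) to $\partial N\subset Q$ therefore gives the following fact.

> **(2.2)** If an isotopy of $Q$ takes one Heegaard surface for $N$ to another, then the resulting map between the two surfaces is also realised by an isotopy of $N$.

So we may work in $Q$.

A *name* is a formal symbol $\tau X$, where $\tau\in\mathcal D$ and $X$ is an explicit surface. A *relation* is a true assertion that $X$ is isotopic to $\tau X'$. We shall accumulate a finite set $\mathcal R$ of relations. Write $\approx$ for the $\mathcal D$-invariant equivalence relation on names that it generates. The phrase *we may arrange* means that we add to $\mathcal R$ a finite computable set of relations, depending only on $N$ and the genus.

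Regard $\mathcal R$ as a finite graph whose edges are labelled by elements of $\mathcal D$. The set $\{\tau: X\approx\tau X'\}$ is empty unless $X$ and $X'$ lie in the same component. In that case it is a coset of the subgroup generated by the labels of the cycles in the component. So this set is computable. Our goal is to make $\approx$ agree with isotopy on the twists of a finite list of surfaces that meets every $\mathcal D$-orbit.

## 3. Families of surfaces with bounded area

By geometrisation, the pieces of $Q$ have finite-volume hyperbolic structures, and these can be computed [9]. Let $P$ be the union of the pieces, truncated along horospherical tori. The rest of $Q$ consists of *necks*, each a copy of $T^2\times I$. Divide each neck into two collars and a middle part, and let $Z$ be the union of the middle parts. We take all twists to be supported in $Z$, and we position $N$ so that it contains the necks.

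We now define metrics $m_s$ on $Q$ for $s\ge0$. On $P$, use the hyperbolic metric. Choose a smooth non-decreasing function $\beta\colon[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. On a collar $T\times[0,1]$, where $T\times\{0\}\subset\partial P$ has flat metric $h$, set
$$m_s=(1+s\beta'(x))^2\,dx^2+e^{-2x-2s\beta(x)}h .$$
This is part of a hyperbolic cusp. On $Z$, set $m_s=dx^2+e^{-2s}h_x$, where $h_x$ is a fixed path of translation-invariant metrics that matches the two collars.

The local geometry of $Z$ does not depend on $s$, so its curvature has a computable upper bound. Let $\dot m_s$ denote the derivative in $s$. For any tangent plane $\Pi$,
$$\tfrac12\operatorname{tr}_\Pi\dot m_s\le 1/s\ \text{ everywhere},\qquad \tfrac12\operatorname{tr}_\Pi\dot m_s\le-1\ \text{ on }Z. \tag{1}$$

The *size* of a surface is its $m_0$-area outside $Z$ plus the sum, over the collars, of the greatest $m_0$-length of its intersection with a level torus. Twisting does not change size. We have $\int_0^1s\beta'e^{-s\beta}\,dx\le1$. So the co-area formula shows that the $m_s$-area outside $Z$ is at most the size. The $m_s$-area inside $Z$ tends to zero as $s\to\infty$.

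We use the following min-max theorem [4, Theorem 2.1]. Let $X_v$, for $v\in I^k$, be a smooth family of connected genus $g$ surfaces in a closed orientable Riemannian 3-manifold. Consider the families $\phi_v(X_v)$, where $\phi_v$ is a smooth family of diffeomorphisms equal to the identity for $v\in\partial I^k$. Let $W$ be the infimum of their maximal areas. If $W$ exceeds all the areas over $\partial I^k$, then
$$W=\sum n_i\operatorname{area}(\Gamma_i)$$
for closed embedded minimal surfaces $\Gamma_i$ and positive integers $n_i$. The genus bound in that theorem gives $-\sum n_i\chi(\Gamma_i)\le2g$. The same conclusion holds when $W$ is the infimal area in the isotopy class of a possibly disconnected incompressible surface of genus $g$ in $Q$ [14].

**Proposition 3.1.** *Given $g$ and $A$, one can compute a constant $C$ with the following properties.*

1. *Let $X_v$, for $v\in I^k$, be a smooth family of connected surfaces of genus at most $g$, with size at most $A$ over $\partial I^k$. Then there is a family $\phi_v(X_v)$ as above, all of whose members have area at most $C$ in $P$.*
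2. *Every incompressible surface of genus at most $g$ is isotopic to one with area at most $C$ in $P$.*

*Proof.* We prove both parts together. Let $W(s)$ be the relevant infimum for $m_s$. Choose $\kappa>0$ strictly greater than the curvatures in $Z$, and set $\delta=1/(8\kappa+4)$. Take $s_0>2/\delta$ so large that the boundary surfaces have area less than $A+1$ for all $s\geq s_0$. Let $s_1=s_0+2W(s_0)+1$.

Perturb the path $m_s$ slightly on $[s_0,s_1]$. By White's structure theorem [21], transversality and Sard's theorem, we can ensure that for almost every $s$ all closed embedded minimal surfaces are non-degenerate. This is the perturbation used in the proof of [12, Lemma 2]. We make it small enough that the following hold:

- Areas change by a factor of less than $2$.
- The curvature is at most $-1/2$ outside $Z$ and at most $\kappa$ in $Z$.
- The two bounds in (1) hold with $\delta$ and $-1/2$ respectively.

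Set $C_0=\max(2A+2,\ 16\pi g+8\kappa+4)$. If $W(s)\le C_0$ for some $s\in[s_0,s_1]$, then $C=2C_0+1$ has the required property. Suppose that there is no such $s$. Then each $W(s)$ is realised by minimal surfaces as above.

The function $W$ is Lipschitz. The non-degenerate minimal surfaces lie on countably many branches that vary smoothly with $s$. So, almost everywhere, $W$ agrees with one of countably many differentiable functions of the form $\sum n_i\operatorname{area}(\Gamma_i(s))$. Two Lipschitz functions have the same derivative at almost every point where they agree. By the first variation formula, for almost every $s$ there is therefore a realisation of $W(s)$ with
$$W'(s)=\sum n_i\int_{\Gamma_i}\tfrac12\operatorname{tr}\dot m_s\ \le\ -\tfrac12a+\delta W(s),$$
where $a=\sum n_i\operatorname{area}(\Gamma_i\cap Z)$.

Since $W(s_1)\ge0$, we have $W'(s)\ge-1$ on a set of positive measure. For almost every such $s$, it follows that $a\le2+2\delta W$. The Gauss equation and the Gauss–Bonnet theorem give $\frac12(W-a)-\kappa a\le4\pi g$. Hence
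$$W\le8\pi g+(2\kappa+1)a\le8\pi g+4\kappa+2+\tfrac12W .$$
So $W\le C_0$, a contradiction. $\square$

To turn area into combinatorics, we need a selection lemma. A *flag* in a cell decomposition is a non-empty chain of closed cells ordered by inclusion. Thus the flags are the simplices of the barycentric subdivision.

**Lemma 3.2.** *Let $\Omega_0,\Omega_1,\Omega_2$ be balls with normalised Lebesgue measure. Let $G$ be an open subset of $I^2\times\Omega_0\times\Omega_1\times\Omega_2$, each of whose slices $G_v$ has measure greater than $1-10^{-4}$. Then there is a cell decomposition of $I^2$, and an element of $\Omega_i$ for each cell of codimension $i$, with the following property. For every flag, and every $v$ in its smallest cell, the elements assigned to the flag extend to a triple in $G_v$.*

*Proof.* Call $(\omega_0,\omega_1)$ *good at $v$* if the $\omega_2$ that complete it to a point of $G_v$ have measure greater than $0.99$. Call $\omega_0$ *good at $v$* if the $\omega_1$ that complete it to a good pair have measure greater than $0.99$. Both conditions are open in $v$. By Fubini's theorem, each $v$ has a good $\omega_0$.

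Choose a grid so fine that each closed square has an $\omega_0$ that is good throughout it. Subdivide the edges so that each closed segment has an $\omega_1$ that forms a good pair with the element of each adjacent square, throughout the segment. At most eight such pairs meet at a vertex, so a single $\omega_2$ completes them all. $\square$

If $G$ is independent of the horizontal coordinate near a vertical side, the choices along that side can be made in advance from the data on that side alone.

Choose three fine geodesic triangulations $\mathcal T_0,\mathcal T_1,\mathcal T_2$ of a large compact part of the interior of $P$, in general position. Choose them so that $\mathcal T_i$ has a subcomplex $P_i$ isotopic to $P$, with each $P_i$ in the interior of the next. For non-empty $J\subset\{0,1,2\}$, the *net* $K_J$ is the intersection of $P_{\max J}$ with the union of the 2-skeleta of the $\mathcal T_i$ for $i\in J$. If $J\subset J'$, then $K_J\subset K_{J'}$. The complementary regions of a net are convex balls and enlarged necks.

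Let $\Omega_i$ parametrise small displacements of the vertices of $\mathcal T_i$. We identify displaced nets with the original ones by small isotopies. The *weight* of a surface is its number of intersections with the edges of a net, including the edges where faces cross. The points of these edges move submersively with the parameters. So the area formula bounds the mean weight by a computable multiple of the area in $P$.

For a family as in Proposition 3.1, Lemma 3.2 therefore assigns to each flag $\sigma$ a displaced net $K_\sigma$. The surfaces over the smallest cell of $\sigma$ are transverse to $K_\sigma$ and have bounded weight. If $\sigma\subset\sigma'$, then $K_\sigma\subset K_{\sigma'}$.

## 4. Windows and incompressible surfaces

In this section, $X$ is an admissible or incompressible surface of bounded genus. A *compressing curve* is an essential curve in $X$ that bounds a compression disc. It is *negative* or *positive* according to the side of the disc, and it may be both. We use two consequences of innermost disc arguments.

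- If a disc or sphere meets $X$ transversely in closed curves, and some of these are essential in $X$, then an innermost essential one is a compressing curve.
- If a ball contains an essential curve of $X$, then so does its boundary. Otherwise, a component of $X$ would have trivial image in $\pi_1Q$.

A *window* is a compact submanifold $Y\subset Q$ whose components are balls, $\pi_1$-injective solid tori, or product neighbourhoods of pairwise non-isotopic incompressible tori. We call components of the last kind necks as well. The exterior of a net is a window.

Let $X$ be transverse to $\partial Y$. The *labels* of $(X,Y)$ are the signs of the compressing curves that lie in $Y$. Shrinking $Y$ can only remove labels. A compressing curve is *peripheral* if it is a component of $X\cap\partial Y$. A *trivial surgery* is a surgery along a disc whose boundary is inessential in $X$, after which the resulting sphere is discarded. Since $Q$ is irreducible, this preserves the isotopy class of $X$.

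**Lemma 4.1.** *Suppose that there is no peripheral compressing curve. Then trivial surgeries in $Y$ turn $X$ into a surface $\widehat X$ such that every curve of $\widehat X\cap\partial Y$ that is inessential in $\widehat X$ bounds a disc component of $\widehat X\cap Y$. Every compressing curve of $\widehat X$ in $Y$ bounds a compression disc in $Y$ on the same side.*

*Proof.* Curves that are inessential in $\partial Y$ are inessential in $X$. Surger along them just inside $Y$. From now on, we shrink $Y$ slightly so that the resulting boundary-parallel discs lie outside it.

Suppose that some remaining curve is inessential in $X$, and take one that is innermost in $X$. No torus of $\partial Y$ compresses away from the component that it bounds, since that component is $\pi_1$-injective and $Q$ is irreducible. So our curve bounds a meridian disc of a solid torus of $Y$. Cutting along this disc gives a ball, whose boundary contains no essential curve of $X$. Further trivial surgeries replace the part of $X$ in this solid torus by meridian discs. Repeating this gives $\widehat X$.

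Let $D$ be a compression disc with boundary in a component $Y_1$ of $Y$. Curves of $D\cap\partial Y_1$ that are inessential in $\partial Y_1$ can be removed. If any others remain, an innermost one bounds a meridian disc of $Y_1$ that misses $\widehat X$. Then $\partial D$ lies in the complementary ball. The boundary of that ball contains a peripheral compressing curve, which is a contradiction. $\square$

We call $\widehat X$ the *cleaning* of $X$. It is obtained by cutting $X$ along its inessential curves of intersection with $\partial Y$, capping off inside $Y$, and discarding spheres. As $Y$ is irreducible, $\widehat X$ is unique up to isotopy supported in $Y$. It is also unaffected by preliminary trivial surgeries in $Y$. Such surgeries preserve the isotopy classes of essential curves of $X$ that lie in $Y$.

The pair $(Y,\widehat X-Y)$ is the *frame* of $(X,Y)$. For nets and bounded weight, there is a finite computable list of frames, up to isotopy preserving the net. This is because cleaning removes all closed curves in the faces.

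**Lemma 4.2.** *Fix a frame. One can construct a finite list of surfaces, called models, with the following property. Whenever $(X,Y)$ has this frame and no labels, $\widehat X$ is isotopic within $Y$ to $\tau X_0$, where $X_0$ is a model and $\tau$ is supported in $Y$. We may arrange that the name $\tau X_0$ is unique up to $\approx$.*

*Proof.* The surface $\widehat X\cap Y$ is incompressible in $Y$. So it consists of meridian discs, boundary-parallel annuli, spanning annuli in necks, and boundedly many tori. With its boundary fixed, it is determined by finite data and by the twisting of the spanning annuli. A twist in a neck preserves its isotopy class rel boundary exactly when there are no spanning annuli there, or when the twist is along their slope. Choose one model for each orbit, and add the relations given by generators of these stabilisers. $\square$

Call this name the *value* of $(X,Y)$. Suppose that $Y'\subset Y$, that both frames come from finite lists, and that $(X,Y)$ has no labels. Then we may arrange that the two values agree. To do so, compute the value in $Y$ of each relevant model for $Y'$, and add the resulting relation.

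**Proposition 4.3.** *One can list the $\mathcal D$-orbits of incompressible surfaces of genus at most $g$ in $Q$. Given two such surfaces $F$ and $F'$, one can compute the set of $\tau$ for which $F$ is isotopic to $\tau F'$. The same holds for closed incompressible surfaces in $N$.*

*Proof.* By Proposition 3.1(2), each such surface can be given bounded weight in some net. So the models of Lemma 4.2 meet every orbit.

Let $X_0$ and $X_1$ be connected surfaces in this list. An isotopy from $X_0$ to $\tau X_1$ is a one-parameter family whose ends have bounded size, whatever $\tau$ is. Proposition 3.1 and Lemma 3.2 give a sequence of nets along it, with bounded weight, such that consecutive nets are nested. We may arrange that the value is constant along any such sequence. The first and last nets are chosen in advance, independently of $\tau$. So we may also arrange that the first value is $X_0$ and the last is $\tau X_1$. Hence $X_0\approx\tau X_1$.

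This computes the required set for connected surfaces in the list. Any other connected incompressible surface can be matched with a twist of a listed one by search. Two incompressible surfaces are isotopic exactly when their components can be paired off into isotopic pairs [19, Section 5]. So the disconnected case follows by intersecting cosets.

To list the surfaces $F$ in $N$, list the surfaces $F\cup\partial N$ in $Q$ and recognise $\partial N$ among their components. Closed incompressible surfaces in $N$ that are isotopic in $Q$ are isotopic in $N$ [19]. $\square$

In particular, admissibility is decidable. One checks that the surface separates, constructs the characteristic compression bodies on its two sides, and compares their union with $N$.

## 5. Generalised Heegaard splittings

Fix $g\ge2$. From now on, admissible surfaces have genus $g$. We assume Theorem 1.1 in genus less than $g$ for all manifolds of hyperbolic type.

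A *cut* consists of the following data:

- a closed surface $F\subset N$, possibly empty, with genus at most $g$ and no sphere components, that divides $N$ into $N_-$ and $N_+$;
- a Heegaard surface of genus less than $g$ for each component of $N_-$ and $N_+$.

We call these components the *pieces*, and their Heegaard surfaces the *thick surfaces*. We require $F$ to lie on the positive side of the thick surfaces in $N_-$, and on the negative side of those in $N_+$. Amalgamation then gives a Heegaard surface for $N$, which is well defined up to isotopy and constructible [10, Propositions 3.1 and 3.3]. We require its genus to be at most $g$. The cut *represents* the stabilisation of this surface to genus $g$.

A disc or sphere in a piece is *aligned* if it meets the thick surface in one circle. There are two *moves* on cuts.

- Given an aligned sphere, delete everything in the ball that it bounds in $N$, and cap off the thick surface with a disc.
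- Given an aligned disc with boundary in $F$, transfer its neighbourhood to the other side of $F$. This surgers $F$ and one thick surface. If $F$ acquires a sphere component, delete it along with everything in the ball that it bounds.

Transferring a disc does not change the amalgamation. A deletion removes a connected summand that is a Heegaard splitting of $S^3$, and this is standard [20]. So moves preserve the surface that is represented.

We use two results about a Heegaard splitting of a compact orientable 3-manifold in which all spheres separate and no boundary component is a sphere.

- Any disjoint collection of essential discs and spheres can be aligned by an isotopy [16].
- Two properly isotopic aligned essential discs or spheres are related by two operations [5]. One is an ambient isotopy that returns the Heegaard surface to itself. The other passes a stabilisation across the disc or sphere.

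**Proposition 5.1.** *We may arrange that each cut $c$ has a name $\ell(c)$ for the surface that it represents, with the following properties up to $\approx$. The names are twists of a finite list of surfaces. The assignment is $\mathcal D$-equivariant. It is invariant under isotopy, under moves, and under those stabilisations of thick surfaces that result in a cut.*

*Proof.* Call a cut *terminal* if $F$ is incompressible. We treat these first.

By Proposition 4.3, we may choose one $F$ from each orbit. By Lemma 2.1 and the inductive hypothesis, we know the thick surfaces in each piece modulo the twists of that piece, together with their stabilisers. Each twist of a piece is isotopic in $N$ to a computable element of $\mathcal D$. So we obtain a finite list of terminal cuts, and we construct the surfaces that they represent. After adding the relations given by the stabilisers, every cut along this $F$ has a well-defined name. We also add the relations that come from stabilising a thick surface in a listed cut.

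Next, compute generators $\tau_i$ for the stabiliser of $F$ in $\mathcal D$. Realise them by homeomorphisms $h_i$ that preserve $F$. For each listed cut $c$, add the relation $\ell(h_ic)\approx\tau_i\ell(c)$. This then holds for every cut along $F$, because conjugation by $h_i$ takes a twist of a piece to another with the same image in $\mathcal D$.

Any homeomorphism that preserves $F$ and is isotopic to a twist is a product of the $h_i^{\pm1}$ and a homeomorphism isotopic to the identity. By Lemma 2.1(3), the latter preserves the isotopy class of the thick surface in each piece that is not a product. In the product pieces, we can destabilise to the unique minimal splitting for the given partition. So $\ell$ is well defined and equivariant on terminal cuts.

We need one more set of relations. Consider generalised Heegaard splittings with three thick levels, such that the thick surfaces have genus less than $g$ and the thin surface is incompressible of genus at most $2g$. As above, these form a finite computable list modulo $\mathcal D$. The middle level can be amalgamated with the lower level or with the upper level. Whenever both results are cuts, add the relation between their names.

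We now define $\ell$ in general, by induction on the sum of $2\operatorname{genus}(F')-1$ over the components $F'$ of $F$. If $c$ is not terminal, some piece contains an essential disc or sphere. Align it and perform the move. This reduces the sum, and we define $\ell(c)$ to be the name of the result. By [5] and the inductive hypothesis, the alignment does not matter. We must show that the choice of disc or sphere does not matter.

First note that moves along inessential objects give nothing new. A move along an inessential sphere destabilises a thick surface some number of times. A move along a disc with inessential boundary has the same effect as a move along a sphere.

Two disjoint essential objects can be aligned simultaneously. The two moves can then be made in either order with the same result, where a move is omitted if its disc or sphere has been deleted. By induction, the two objects give the same name.

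Within $N_-$, any two essential discs or spheres are joined by a sequence in which consecutive terms are disjoint. This follows by surgery along innermost circles and outermost arcs. The same holds in $N_+$. So we are done unless both sides contain essential objects, and every one on the negative side meets every one on the positive side. In that case, the pieces are irreducible and all the discs have boundary on a single component $F_0$ of $F$.

Let $C_\pm$ be the characteristic compression bodies of $F_0$ in $N_\pm$. Then $F_0$ is a strongly irreducible Heegaard surface for $N_0=C_-\cup C_+$. So $\partial N_0$ is incompressible in $N_0$ [3]. By the maximality of $C_\pm$, the surface $(F-F_0)\cup\partial N_0$ is incompressible in $N$.

Moves along a complete system of discs in $C_\pm$ give thick surfaces for $N_\pm-C_\pm$. The original thick surfaces of $N_\pm$ are recovered from these by amalgamating with the trivial splitting of $C_\pm$ and stabilising. So we have a splitting with three thick levels, whose middle level is $F_0$. Up to stabilisation, the terminal cuts reached by compressing $F$ completely to one side or the other are its two partial amalgamations. Their names have already been related.

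Thus $\ell(c)$ is well defined. Equivariance follows by induction. So does invariance under stabilisation, because the stabilisation can be placed away from the next move. $\square$

A *weak reducing pair* $(d,e)$ on a Heegaard surface $H$ consists of a negative and a positive compressing curve that are disjoint. It determines a cut. The thick surfaces are obtained by compressing $H$ along $d$ and along $e$ separately. The surface $F$ is obtained by compressing along both, with spheres deleted as above. Write $\ell(d,e)$ for the name of this cut. By (2.2), this is defined for weak reducing pairs on any admissible surface. It is computable when the pair is explicit.

**Lemma 5.2.** *Weak reducing pairs that share a negative curve, or share a positive curve, have the same name up to $\approx$.*

*Proof.* Consider $(d,e)$ and $(d,e')$. Surgery along outermost arcs reduces us to the case where $e$ and $e'$ are disjoint. Each of the two cuts is then taken, by at most one move, to the cut obtained by compressing along $d$, $e$ and $e'$. The other case is symmetric. $\square$

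## 6. Compressible surfaces in windows

Let $X$ be admissible. Call $(X,Y)$ *balanced* if it has both labels or neither. A *witness* for $(X,Y)$ is one of the following:

- a weak reducing pair $(d,e)$ in $Y$, with name $\ell(d,e)$;
- an isotopy within $Y$ from $\widehat X$ to $\tau X_0$, with name $\tau X_0$. Here $\tau$ is supported in $Y$, and $X_0$ belongs to a finite list of admissible *models* for the frame.

A frame is *settled* once we have chosen its models and arranged two things. First, every balanced $(X,Y)$ with this frame has a witness. Second, all its witnesses have the same name up to $\approx$. This name is the *value* of $(X,Y)$. For explicit $(X,Y)$, the value can be found by search.

Lemma 4.2 deals with the case of no labels. Suppose instead that $(X,Y)$ has both labels and a peripheral compressing curve, say a negative one $c$. Then $c$ forms a weak reducing pair with every positive curve in $Y$. By Lemma 5.2, all weak reducing pairs in $Y$ have the same name. We take this to be the value, and no frame is needed. These two cases settle every frame whose window consists of balls.

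**Lemma 6.1.** *Consider finitely many pairs of windows $Y'\subset Y$, with finitely many settled frames. We may arrange that, whenever $X$ is balanced in both $Y'$ and $Y$, its two values agree.*

*Proof.* A weak reducing pair in $Y'$ is also one in $Y$. Otherwise, trivial surgeries and an isotopy in $Y'$ take $X$ to $\tau X_0$, where $X_0$ is a model for $Y'$. These operations do not change the value in $Y$. So it suffices to compute the value of $(X_0,Y)$ for each model that is balanced in $Y$, and to relate it to $X_0$. $\square$

We use the following fact about a cell decomposition of the square.

> **(6.2)** Suppose that each flag has a set of labels, and that enlarging a flag can only remove labels. Suppose that flags in the bottom side have the negative label, and flags in the top side have the positive label. Then there is a sequence of balanced flags from the left side to the right side, in which consecutive flags are nested.

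Indeed, flags are the vertices of a triangulation of the square whose edges join nested flags. If the sequence did not exist, there would be a path of unbalanced flags from the bottom to the top. Each of these has exactly one label. That label cannot change along the path, which is a contradiction.

**Proposition 6.3.** *Any frame whose window consists of balls and solid tori can be settled.*

*Proof.* Let $X=\widehat X$ have both labels in $Y$. Choose a meridian disc for each solid torus, and let $R$ be their union. A *state* consists of a surface isotopic to $X$ within $Y$, together with one, two or three parallel copies of $R$ transverse to it.

Cutting $Y$ along these copies gives a window of balls. The surface meets the boundary of $R$ in a fixed finite set, so there are finitely many frames. Each balanced state therefore has a value. By Lemma 6.1, we may arrange that adding or removing copies of $R$ does not change the value, provided that both states are balanced.

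Take the models of all these frames to be models for $Y$. Since $X$ is clean, trivial surgeries in $Y$ are realised by isotopies within $Y$. So a witness for a state is a witness for $(X,Y)$.

By Lemma 4.1, $X$ has compression discs in $Y$ on both sides. To *shrink* a disc, take two parallel copies of it and make each very small, by an isotopy supported near the disc. In a generic one-parameter family, at least one of the two small copies misses $R$ at every moment. Shrinkings of disjoint discs commute.

Consider the path that starts with a negative disc shrunk, returns to $X$, and ends with a positive disc shrunk. Along it, choose transverse copies of $R$ close to $R$. The label passes from negative to positive, so some state is balanced. This proves that a witness exists.

Now take two witnesses. Associate a path of surfaces to each of them as follows.

- For a model, use a generic path of the kind just described, fixed in advance. Only finitely many states occur along it, up to isotopy. So we may arrange that each balanced one has the model as its value.
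- For a weak reducing pair, use a constant path in which both discs are shrunk away from $R$. Every state along it has the name of the pair as its value.

These two paths are the vertical sides of a square of surfaces, with a shrunk negative disc at every point of the bottom and a shrunk positive disc at every point of the top. To build it, transport the four discs to $X$ along the given isotopies, shrinking them at each time. Join the two negative discs by a sequence of compression discs in $Y$ in which consecutive terms are disjoint. Shrink each disc in the sequence before restoring the previous one. Do the same for the positive discs. The resulting loop of surfaces contracts to $X$ when all the shrinkings are undone at once.

Apply Lemma 3.2, with the $\Omega_i$ parametrising disjoint families of copies of $R$ very close to $R$, and with $G$ the condition of transversality. By (6.2), a sequence of balanced states joins the two vertical sides. The value is constant along it, so the two witnesses have the same name. $\square$

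For a neck, we shall cut along an annulus. The new difficulty is that the surface may meet this annulus in arbitrarily many essential circles.

**Proposition 6.4.** *Any frame whose window consists of balls and necks can be settled.*

*Proof.* Again let $X=\widehat X$ have both labels. We ignore components of $Y$ that miss $X$, since twists in them preserve $X$.

In each remaining neck $C$, let $b$ be the slope of a curve of $X\cap\partial C$. Choose a slope $a$ that meets $b$ once, and a spanning annulus of slope $a$. Let $R$ be the union of these annuli. The twists in $C$ are generated by $\tau_a$ and $\tau_b$. The twist $\tau_a$ preserves $R$. The twist $\tau_b$ can be supported in a collar of $\partial C$ so as to preserve $X$. Once the models have been chosen, we record in $\mathcal R$ that $\tau_b$ and the twists in the ignored components fix them. So every witness of the second kind can be written using only twists that preserve $R$.

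Define states as before, and let $\mathbf A$ denote the copies of $R$ in a state. We require that the spanning arcs of $X\cap\mathbf A$ in different copies of the same annulus have bounded relative twisting.

This requirement holds in a generic two-parameter family when the copies are close enough to $R$. Indeed, $X\cap R$ then has at most two singular points, each with at most four branches. A spanning arc in a nearby copy follows a path in this graph that repeats no edge. Two such paths can cross only at the singular points.

We shall assign a value to each balanced state, with these properties:

1. It is the name of a witness for $(X,Y)$, and the models needed form a finite computable list.
2. It is the name of every weak reducing pair that misses $\mathbf A$.
3. It is computable for explicit states, and equivariant under the twists $\tau_a$.
4. It is the same for balanced states with $\mathbf A\subset\mathbf A'$.

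Given this, the path and square arguments of Proposition 6.3 apply unchanged. Property 3 takes care of a vertical side that belongs to a twisted model.

*Removing inessential circles.* Suppose that some circle of $X\cap\mathbf A$ is inessential in $\mathbf A$ and essential in $X$. Then there is a peripheral compressing curve, and weak reducing pairs define the value. Otherwise, remove all circles that are inessential in $\mathbf A$ by trivial surgeries.

Call the remaining circles *ribs*. If an annulus of $\mathbf A$ has ribs, its two *ends* are the sub-annuli that run from $\partial C$ to just short of the nearest rib. Let $E$ be the union of all the ends and all the annuli with no ribs. Then $X\cap E$ consists of boundedly many arcs.

A component of $X\cap Y$ cut along $\mathbf A$ is *plain* if it is an annulus bounded by two ribs. Every other component meets $\partial Y$ or has negative Euler characteristic. So only boundedly many ribs adjoin components that are not plain.

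*Detours.* The union of $\mathbf A$ and the plain annuli is the product of a graph with a circle. A thin neighbourhood of it has the form $B\times S^1$, where $B$ is a surface. Away from $E$, the surface $X$ meets this neighbourhood in $\lambda\times S^1$, where $\lambda$ is a 1-manifold in $B$. Since $X$ is not a torus, $\lambda$ has no closed components. By the previous paragraph, it has at most $m$ components, where $m$ is bounded.

A *detour* in $C$ is an annulus $\alpha\times S^1$, where $\alpha$ is an embedded arc in $B$ that joins the two boundary components of $C$. There is a detour for which $\alpha$ crosses each component of $\lambda$ at most once. Call a detour *short* if $|\alpha\cap\lambda|\le m$.

Any two short detours are joined by a sequence of detours in which consecutive terms are disjoint and each term crosses $\lambda$ at most $2m$ times. To see this, use the embedded arcs formed from an initial segment of one arc and a final segment of the other. These are the unicorn paths of [6].

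Any given compressing curves that miss $\mathbf A$ also miss the plain annuli. So they miss all the detours, provided that the neighbourhood is thin enough.

*Auxiliary windows.* We shall cut the necks along one of the following:

- the set $E$;
- one detour, or two disjoint detours, in each neck, each with at most $2m$ crossings;
- the union of $E$ with one short detour in each neck, where the detour meets $E$ only in components of $E$ that it contains.

In each case, we cut along boundedly many annuli. They meet $X$ in boundedly many arcs and circles, and the spanning arcs have bounded relative twisting. So, after an isotopy supported in $Y$ and a twist, the frame belongs to a finite computable list.

We use the first kind of window only when there are no labels, so Lemma 4.2 applies to it. The other kinds consist of solid tori, so Proposition 6.3 applies to them. We transport the values back by the twist.

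In a neck where no annulus joins the two boundary components, no normalising twist is needed. In any other neck, the twist is unique, except for a power of $\tau_a$ when there are no spanning arcs. In that case $\tau_a$ preserves the frame. For each model $X_0$, compute the value of the surface $\tau_a(X_0)$ and relate it to the name $\tau_aX_0$. Since $\ell$ is equivariant, this removes the ambiguity. We also apply Lemma 6.1 to the inclusions among these windows.

*The value of a state.* Suppose first that the state has no labels. After cleaning, the components of $X\cap Y$ cut along $\mathbf A$ are discs and $\pi_1$-injective annuli. Gluing them along the ribs again gives discs and such annuli. So the window obtained by cutting along $E$ has no labels, and we use its value.

Suppose next that the state has both labels. Cut along a short detour in each neck. Both labels persist, and we use the value of this window. They also persist along the sequences of detours described above. So by Lemma 6.1, the choice of short detours does not matter.

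Properties 1, 2 and 3 follow from the construction. To prove property 4, let $\mathbf A\subset\mathbf A'$ be balanced states. If some circle is inessential in $\mathbf A'$ and essential in $X$, then some weak reducing pair misses $\mathbf A'$, and property 2 applies. Otherwise, remove the inessential circles, and let $E'$ be the set $E$ for $\mathbf A'$. Each plain annulus for $\mathbf A$ is a union of plain annuli for $\mathbf A'$, and so it misses $E'$. There are three cases.

- Neither state has labels. Then $E\subset E'$, and Lemma 6.1 applies.
- Both states have both labels. Then a short detour for $\mathbf A$ is also one for $\mathbf A'$.
- The state $\mathbf A$ has both labels and $\mathbf A'$ has none. Let $\Delta$ be a union of short detours for $\mathbf A$. The window cut along $E'\cup\Delta$ has no labels. It lies in the window cut along $E'$, and also in the window cut along $\Delta$. Two applications of Lemma 6.1 finish the proof. $\square$

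## 7. The algorithms

We prove Theorem 1.1 by induction on the genus $g$, for all manifolds of hyperbolic type at once. We may assume that $N=M$ is not a product. Then $N$ has no Heegaard surface of genus less than $2$, and every Heegaard surface compresses on both sides.

**Step 1.** *Incompressible surfaces and cuts.*

Construct $Q$, its hyperbolic pieces and the nets. Apply Proposition 4.3. Then use the inductive hypothesis to construct the names and relations of Proposition 5.1.

**Step 2.** *A list that meets every orbit.*

Any Heegaard surface lies in a sweepout of $N$. Truncate the sweepout so that its end surfaces consist of parts of $\partial N$ together with very thin tubes around the spines. We take the spines to be in general position with respect to the level tori of the collars. The ends then have bounded size. They also carry compressing curves of arbitrarily small diameter, negative at one end and positive at the other.

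Apply Proposition 3.1 and then Lemma 3.2. In the definition of $G$, include the condition that at each end the nets miss a compressing curve of the appropriate sign. This excludes only a set of very small measure. We obtain a sequence of nets of bounded weight, with consecutive terms nested, that starts with the negative label and finishes with the positive label. So one of them is balanced.

Settle the finitely many frames that can arise, using Proposition 6.4. Every genus $g$ Heegaard surface now has a witness. So it is isotopic to a twist of a model, or of a surface listed in Proposition 5.1. Move these finitely many surfaces into $N$ by search, and call them $H_1,\dots,H_r$.

**Step 3.** *A complete set of relations.*

Fix an explicit truncated sweepout through each $H_i$. Suppose that $H_i$ is isotopic to $\tau H_j$. The isotopy carries the sweepout of $H_i$ to a sweepout through $\tau H_j$. Any two spines of a compression body differ by edge slides, and the product structure between the spines is unique up to isotopy. So we can continue through sweepouts to the twist by $\tau$ of the chosen sweepout of $H_j$, as in [4, Section 1].

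Truncating close to the spines gives a square of surfaces. Those along the bottom have small negative compressing curves, and those along the top have small positive ones. All the boundary surfaces have bounded size, and the bound depends neither on $\tau$ nor on the isotopy.

Apply Proposition 3.1. Then apply Lemma 3.2, with the extra condition on $G$ from Step 2 along the top and bottom. All the weights are bounded. Settle the resulting finite list of frames, and apply Lemma 6.1 to the inclusions between nets.

The nets along the two vertical sides are chosen in advance. These choices do not depend on $\tau$, which is supported away from all the nets. So we may arrange that every balanced flag in the left side has value $H_i$, and every balanced flag in the right side has value $\tau H_j$.

By (6.2), a sequence of nested balanced flags joins the two sides, and the value is constant along it. Hence $H_i\approx\tau H_j$.

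Every relation added in this step comes from the finite list of frames or from the fixed sweepouts. So the algorithm constructs $\mathcal R$ without knowing $\tau$ or the isotopy. Since all the relations in $\mathcal R$ are true, $H_i$ is isotopic to $\tau H_j$ if and only if $H_i\approx\tau H_j$. By (2.2), isotopy in $Q$ and isotopy in $N$ agree here.

**Step 4.** *The classification.*

Keep one $H_i$ from each component of the graph $\mathcal R$ that meets the list. Let $S_i$ be the subgroup generated by the labels of the cycles in that component. This gives the classification in genus $g$ and completes the induction. The Heegaard genus is the least $g$ for which the list is non-empty.

Given two Heegaard surfaces, search for isotopies that take them to $\tau H_i$ and $\tau'H_j$. The search terminates. The surfaces are isotopic exactly when $i=j$ and $\tau S_i=\tau'S_i$. This proves Theorem 1.1. $\square$

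Corollary 1.2 follows because two tunnel syst ems are slide-equivalent exactly when the associated Heegaard surfaces of the link exterior are isotopic.

For Corollary 1.3, note that by Mostow–Prasad rigidity and [19], any homeomorphism of $M$ is isotopic, up to a twist, to one of finitely many. These are obtained by gluing isometries of the hyperbolic pieces, and so they can be computed [9]. Apply each of them to the first surface, and use Step 4 to decide whether the result lies in the $\mathcal D$-orbit of the second. $\square$
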